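\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{The sharp asymptotic constant in the quantitative Wulff inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^n$ be a convex body and $E$ an arbitrary set of finite perimeter, with Wulff deficit $\delta$ and Fraenkel asymmetry $\alpha$ relative to $K$. We prove that
$$
\alpha\le n\sqrt{2\delta}+C(n)\,\delta^{\frac{n}{2n-1}} .
$$
The coefficient $n\sqrt2$ is optimal in every even dimension. In the plane no remainder is needed, and the best inequality is $\alpha^2\le 8\delta$. The main step shows that $E$ is within $C(n)\delta^{n/(2n-1)}$, in measure, of a convex body with the same volume and no larger anisotropic perimeter.
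\end{abstract}

\section{Introduction}
This article is devoted to the following problem, in dimension $n\ge2$:
\begin{equation}\label{pb}
m_n=\lim_{t\to0^+}\ \inf\left\{\frac{\delta(E,K)}{\alpha(E,K)^2}\ :\ 0<\delta(E,K)\le t\right\}.
\end{equation}
The infimum runs over all convex bodies $K\subset \R^n$ and all sets $E\subset\R^n$ of finite perimeter with $0<|E|<\infty$. If $h_K$ is the support function of $K$, the anisotropic perimeter, the deficit and the asymmetry are
$$
P_K(E)=\int_{\partial^*E}h_K(\nu_E)\,d\Ha,\qquad
\delta(E,K)=\frac{P_K(E)}{n|K|^{\frac1n}|E|^{\frac{n-1}{n}}}-1,
$$
$$
\alpha(E,K)=\min\left\{\frac{|E\Delta(x+\rho K)|}{|E|}\ :\ x\in\R^n,\ \rho>0,\ |\rho K|=|E|\right\}.
$$
Wulff's inequality says that $\delta\ge0$, and $m_n$ is the best constant in its quantitative form for sets of small deficit. Neither smoothness nor symmetry is required of $K$, and $E$ need not be convex. Throughout the paper
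$$
\beta=\frac{n}{2n-1}>\frac12 .
$$

\begin{theorem}\label{mainthm}
There is a constant $C$, depending only on $n$, such that for all $K$ and $E$ as above
\begin{equation}\label{main}
\alpha(E,K)\le n\sqrt{2\,\delta(E,K)}+C\,\delta(E,K)^{\beta}.
\end{equation}
Moreover
$$
m_n=\frac1{2n^2}\quad\text{for even } n,\qquad
\frac1{2n^2}\le m_n\le\frac1{2(n^2-1)}\quad\text{for odd } n .
$$
For $n=2$ one can take $C=0$: the inequality $\alpha^2\le8\delta$ always holds, and $8$ is optimal.
\end{theorem}

Most of the work goes into an approximation result of independent interest.

\begin{theorem}\label{thmconv}
There is a constant $C$, depending only on $n$, such that for all $K$ and $E$ as above there exists a convex body $Q$ with
$$
|Q|=|E|,\qquad P_K(Q)\le P_K(E),\qquad |E\Delta Q|\le C\,\delta(E,K)^\beta\,|E| .
$$
\end{theorem}

With the exponent $\frac12$ in place of $\beta$, one could take for $Q$ a homothetic copy of $K$. Any larger exponent shows that non-convex sets play no role in \eqref{pb}.

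Let us recall what is known. Figalli, Maggi and Pratelli \cite{FMP} proved that
\begin{equation}\label{FMP}
\alpha(E,K)\le \frac{181\,n^7}{(2-2^{1-1/n})^{3/2}}\sqrt{\delta(E,K)} .
\end{equation}
The power of $n$ was lowered by Segal \cite{Segal} and, for convex $E$, by Harutyunyan \cite{Har}, who conjectured that the best constant in $\alpha^2\le C(n)\delta$ has order $n^2$ for convex sets. When $K$ is fixed and equal to a disc, the analogue of \eqref{pb} equals $\pi/(8(4-\pi))$, see \cite{HH,CL}. When $K$ is a polytope, Figalli and Zhang \cite{FZ} compare an arbitrary set with a polytope, with constants depending on $K$. Here the constants must not depend on $K$, so that no regularity estimate for almost minimizers is available.

For convex sets we will use the inequality conjectured by Dar \cite{Dar}, which was proved in the plane by Xi and Leng \cite{XL} and in all dimensions in the recent preprint \cite{DarProof}. Its relevance to stability estimates for convex bodies had already been noticed, see \cite{Segal,XL}. It enters only in Proposition \ref{propconvex}. Theorem \ref{thmconv} and the case $n=2$ do not depend on it.

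Section \ref{strategy} describes the proof, which occupies Sections \ref{prelim} to \ref{conclusion}. Section \ref{final} contains an application to the Brunn--Minkowski inequality. The computations specific to the plane are in the Appendix.

\section{Strategy of the proof of Theorem \ref{mainthm}}\label{strategy}
Let $|E|=|K|=1$ and let $\delta=\delta(E,K)$ be small. Two convex bodies are naturally attached to a bounded set $F$: its convex hull $L$, and the body $Y$ having the same surface area measure as $F$. The first contains $F$, but for $n\geq 3$ its perimeter may be larger. The second has the same perimeter as $F$ and at least the same volume, but it is not clear that it is close to $F$. We will show that, after a small modification of $E$, these two bodies almost coincide.

Given a parameter $\Lambda\ge\sqrt\delta$, we first replace $E$ by the solution $F$ of a penalized problem, in the spirit of the selection principle of \cite{CL}. This changes the set by $O(\delta/\Lambda)$ in measure. In a weak sense, the anisotropic mean curvature of $F$ is $(n-1)\kappa$, with $|\kappa-1|\le2\Lambda$.

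Next we look at the set $Z$ where the boundary of $F$ touches the boundary of $L$. As in Almgren's isoperimetric principle \cite{Alm,KM}, the arithmetic-geometric mean inequality gives
$$
n\le\int_Z\kappa^{n-1}h_K(\nu)\,d\Ha .
$$
This shows at once that the rest of the boundary has area $O(\Lambda)$, which is not enough. The term of order $\Lambda$ is cancelled by the optimality condition for dilations, and we obtain $O(\Lambda^2)$ (see Section \ref{contact}).

The surface area measures of $L$ and $Y$ then differ by $O(\Lambda^2)$. It follows that $|L\Delta Y|=O(\Lambda^{n/(n-1)})$ after a translation (see Section \ref{minkowski}). The choice $\delta/\Lambda=\Lambda^{n/(n-1)}$ gives Theorem \ref{thmconv}.

It remains to treat convex sets. We apply Dar's inequality on dyadic portions of the segment joining the set to $K$, and we add the resulting estimates (see Section \ref{conclusion}).

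\section{Preliminaries}\label{prelim}
\subsection{Notation and known results}\label{known}
The letters $c,C$, and the constants implicit in $O(\cdot)$, are positive and depend only on $n$. We denote by $B_\rho(x)$ the Euclidean ball, and $B_\rho=B_\rho(0)$. We refer to \cite{Maggi} for sets of finite perimeter and to \cite{Sch} for convex bodies.

The surface area measure $S_F$ of a set $F$ is the image under $\nu_F$ of the restriction of $\Ha$ to $\partial^*F$. Thus $P_K(F)=\int h_K\,dS_F$. Besides Wulff's inequality and \eqref{FMP}, we use the following facts.

\begin{itemize}
\item[(F1)] (Minkowski \cite[Section 8.2]{Sch}) A finite measure on $\Sp$ with barycentre $0$, not concentrated on a great subsphere, is the surface area measure of a convex body.
\item[(F2)] (Aleksandrov, see \cite[Notes for Section 2.6]{Sch}) Let $L$ be a convex body. For almost every $\nu\in\Sp$, the function $h_L$ is differentiable at $\nu$ and, with $x(\nu)=\nabla h_L(\nu)$,
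$$
h_L(\nu+\xi)=x(\nu)\cdot(\nu+\xi)+\tfrac12\,\xi\cdot A(\nu)\xi+o(|\xi|^2),\qquad \xi\in\nu^\perp,
$$
for a symmetric operator $A(\nu)\ge0$ on $\nu^\perp$. The absolutely continuous part of $S_L$ has density $\det A(\nu)$.
\item[(F3)] (Diskant \cite[Section 7.2]{Sch}) If $Y,L$ are convex bodies of volume $1$ and $\delta(Y,L)\le d\le1$, then $Y$ contains a translate of $(1-Cd^{1/n})_+L$.
\item[(F4)] (Dar's inequality \cite{DarProof,XL}) If $K,L$ are convex bodies and $M=\max_x|K\cap(x+L)|$, then
$$
|K+L|^{\frac1n}\ge M^{\frac1n}+\left(\frac{|K|\,|L|}{M}\right)^{\frac1n}.
$$
\end{itemize}

The quantities $\alpha$ and $\delta$ are unchanged if we translate or dilate either set, or apply the same invertible linear map to both. By John's theorem we may therefore assume
\begin{equation}\label{normal}
|E|=|K|=1,\qquad B_r\subset K\subset B_R,
\end{equation}
with $r,R$ depending only on $n$.

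Until the end of Section \ref{minkowski} we also assume that $K$ is smooth with positive curvatures, and that $\delta=\delta(E,K)\in(0,\delta_0]$ for a sufficiently small $\delta_0=\delta_0(n)$. No constant will depend on the smoothness of $K$. By \eqref{FMP} we can translate $E$ so that $|E\Delta K|\le C\sqrt\delta$. We fix $\tau\in(0,\delta]$ and set $\Lambda=\delta^{\frac{n-1}{2n-1}}$. Then
\begin{equation}\label{exponents}
\delta\le\Lambda^2\le\delta^\beta=\frac\delta\Lambda=\Lambda^{\frac n{n-1}}\le\sqrt\delta\le\Lambda .
\end{equation}

\subsection{A penalized problem and its optimality conditions}
\begin{proposition}\label{selection}
There exist a set $F$ of finite perimeter with $|F|=1$, a number $\lambda>0$ and a smooth function $\kappa$ with $|\kappa-1|\le2\Lambda$ on $\R^n$, having the following properties. We write $\delta_F=\delta(F,K)$, $\Sigma=\partial^*F$ and $\nu=\nu_F$.
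\begin{itemize}
\item[(i)] $\delta_F\le\delta+\tau$, $\ |E\Delta\lambda F|\le C\delta^\beta$ and $|F\Delta K|\le C\Lambda$.
\item[(ii)] For every $W\subset F$ of finite perimeter,
\begin{equation}\label{inward}
P_K(F)-P_K(F\setminus W)\le(n-1)\int_W\kappa\,dx+|W|^2 .
\end{equation}
\item[(iii)] The support $\overline F$ of the measure $1_F\,dx$ is contained in $B_C$, and $F$ has positive lower density at each point of $\overline F$.
\item[(iv)] One has
\begin{equation}\label{dilation}
\int_\Sigma(\kappa-1)\,x\cdot\nu\,d\Ha=n\delta_F .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Set $D(G)=P_K(G)-n|G|^{\frac{n-1}n}\ge0$. Choose $\chi\in C^\infty_c(\R^n)$ with $0\le\chi\le1$ and $\|\chi-1_E\|_{L^1}\le\tau$. We minimize
$$
J(G)=D(G)+\Lambda\|1_G-\chi\|_{L^1}
$$
among sets of finite measure and finite perimeter.

A minimizing sequence $G_j$ has bounded volumes and perimeters, so we may assume that it converges in $L^1_{loc}$ to a set $G$ of finite measure. By the coarea formula there are radii $\rho_j\to\infty$ such that $G_j\cap B_{\rho_j}\to G$ in $L^1$ and
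$$
P_K(G_j\cap B_{\rho_j})+P_K(G_j\setminus B_{\rho_j})\le P_K(G_j)+o(1).
$$
Since $t\mapsto t^{(n-1)/n}$ is subadditive and $D\geq0$, this gives $D(G_j\cap B_{\rho_j})\le D(G_j)+o(1)$. By lower semicontinuity of the perimeter and Fatou's lemma, $G$ is a minimizer.

Let $v=|G\Delta E|$. From $J(G)\le J(E)$ we get
$$
D(G)+\Lambda v\le n\delta+2\Lambda\tau\le n\delta+\tau .
$$
Hence $v\le(n+1)\delta^\beta\le\frac12$. Since $|G|^{(n-1)/n}\ge1-v$ and $\Lambda\ge n\delta$, we also have
$$
n(1-v)\,\delta(G,K)\le D(G)\le n(1-v)\delta+\tau ,
$$
so that $\delta(G,K)\le\delta+\tau$. We define
$$
\lambda=|G|^{1/n},\qquad F=\lambda^{-1}G,\qquad \kappa(x)=1+\frac{\lambda\Lambda}{n-1}\,\bigl(2\chi(\lambda x)-1\bigr).
$$
As $|\lambda^n-1|\le v$, property (i) and the bound on $\kappa$ follow. Since $|1_{G'}-\chi|=\chi-(2\chi-1)1_{G'}$ for any set $G'$, the set $F$ minimizes
\begin{equation}\label{rescaled}
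F'\longmapsto D(F')-(n-1)\int_{F'}(\kappa-1)\,dx .
\end{equation}
Taking $F'=F\setminus W$ and using $n\bigl(1-(1-u)^{(n-1)/n}\bigr)\le(n-1)u+u^2$ on $[0,1]$, we obtain (ii).

Let $x\in\overline F$ and $u(\rho)=|F\cap B_\rho(x)|>0$. For almost every $\rho$, Wulff's inequality and (ii) give
$$
n u^{\frac{n-1}n}\le P_K(F\cap B_\rho(x))\le P_K(F)-P_K(F\setminus B_\rho(x))+2Ru'\le Cu+2Ru' .
$$
For $\rho\le\rho_0(n)$ the term $Cu$ is at most half of the left-hand side, and integration yields $u(\rho)\ge(\rho/4R)^n$. Since $|F\setminus K|\le C\Lambda$ is small, $\overline F$ lies in the closed ball of radius $R+\rho_0$. This proves (iii).

Finally, take $F'=tF$ in \eqref{rescaled} and differentiate at $t=1$. We find $D(F)=\int_F\dv((\kappa-1)x)\,dx$, which is (iv).
\end{proof}

\section{Most of the boundary of $F$ lies on its convex hull}\label{contact}
Let $L$ be the convex hull of $\overline F$. Since $|K\setminus L|\le C\Lambda$ is small, we have
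\begin{equation}\label{boundsL}
B_{r/2}\subset L\subset B_C .
\end{equation}
We introduce
$$
Z=\Sigma\cap\partial L,\qquad N=\Ha(\Sigma\setminus Z).
$$
At a point of $Z$ the blow-up of $F$ is a half-space, contained in every half-space supporting $L$ there. Thus $L$ has a unique outer normal $\nu_L=\nu$ at such a point, and $x\cdot\nu=h_L(\nu)$.

At a point of $\overline F\cap\partial L$, the set $F$ has positive lower density and upper density at most $\frac12$. By Federer's theorem,
\begin{equation}\label{federer}
\Ha\bigl((\overline F\cap\partial L)\setminus Z\bigr)=0 .
\end{equation}

\begin{lemma}\label{ABP}
For every continuous function $f\ge0$ on $\Sp$,
$$
\int_{\Sp}f\,dS_K\le\int_Z f(\nu)\,\kappa^{n-1}\,d\Ha .
$$
\end{lemma}

\begin{proof}
Let $\Omega\subset\Sp$ be a Borel set of full measure on which the expansion in (F2) holds. Fix $\omega\in\Omega$ and write $x_0=x(\omega)$. This is the only point of $L$ with outer normal $\omega$. It is therefore an extreme point of $L$, and belongs to $\overline F$. Let $H$ be the restriction of $D^2h_K(\omega)$ to $\omega^\perp$. We claim that
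\begin{equation}\label{dets}
\det H\le\kappa(x_0)^{n-1}\det A(\omega).
\end{equation}

For $\eta>0$ let $A_\eta=A(\omega)+\eta I$. Write points as $x=x_0+y+z\omega$, with $y\in\omega^\perp$. If $x\in L$, then $z+y\cdot\xi\le\frac12\xi\cdot A_\eta\xi$ for all small $\xi\in\omega^\perp$. The choice $\xi=A_\eta^{-1}y$ gives $z\le-\frac12y\cdot A_\eta^{-1}y$ on $L\cap\overline U$, where $U$ is a small ball centred at $x_0$. Hence the function
$$
\Phi(x)=z+\tfrac12\,y\cdot A_{2\eta}^{-1}y
$$
is negative on $L\cap\overline U$, except at $x_0$ where it vanishes. The sets $W_\sigma=F\cap U\cap\{\Phi>-\sigma\}$ have positive measure and shrink to $x_0$ as $\sigma\to0^+$.

The vector field $X=\nabla h_K(\nabla\Phi)$ is smooth and takes its values in $K$. Thus $X\cdot e\le h_K(e)$ for all $e$, with equality for $e=\nabla\Phi/|\nabla\Phi|$. For almost every small $\sigma$, the divergence theorem gives
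\begin{align*}
\int_{W_\sigma}\dv X\,dx
&\le\int_{\Sigma\cap U\cap\{\Phi>-\sigma\}}h_K(\nu)\,d\Ha-\int_{F\cap U\cap\{\Phi=-\sigma\}}h_K\Bigl(\frac{\nabla\Phi}{|\nabla\Phi|}\Bigr)d\Ha\\
&=P_K(F)-P_K(F\setminus W_\sigma).
\end{align*}
We use \eqref{inward}, divide by $|W_\sigma|$ and let $\sigma\to0$:
$$
\tr(HA_{2\eta}^{-1})=\dv X(x_0)\le(n-1)\kappa(x_0).
$$
The eigenvalues of $HA_{2\eta}^{-1}$ are positive, so $\det H\le\kappa(x_0)^{n-1}\det A_{2\eta}$. Letting $\eta\to0$ proves \eqref{dets}.

The measure $S_K$ has density $\det H$. By \eqref{dets} and (F2),
$$
\int_{\Sp} f\,dS_K\le\int_\Omega f(\omega)\,\kappa(x(\omega))^{n-1}\,dS_L(\omega)
=\int_{\{x\in\partial^* L\,:\,\nu_L(x)\in\Omega\}}f(\nu_L)\,\kappa^{n-1}\,d\Ha .
$$
The last domain of integration is contained in $\overline F\cap\partial L$, and we conclude by \eqref{federer}.
\end{proof}

\begin{proposition}\label{propcontact}
One has
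$$
N+|L\setminus F|+\Ha(\partial L\setminus Z)\le C\Lambda^2 .
$$
\end{proposition}

\begin{proof}
Integrals over $\Sigma$ and $Z$ are taken with respect to $\Ha$. We will repeatedly use the bounds $\delta_F\le2\Lambda^2$, $\Ha(\Sigma)\le C$, $|x|\le C$ on $\Sigma$, and the relations
$$
\int_\Sigma x\cdot\nu=n,\qquad\int_\Sigma h_K(\nu)=n(1+\delta_F),\qquad
\kappa^{n-1}=1+(n-1)(\kappa-1)+O(\Lambda^2).
$$

\begin{enumerate}
\item We take $f=h_L$ in Lemma \ref{ABP}. By Wulff's inequality and \eqref{dilation},
$$
n|L|^{\frac1n}\le P_L(K)\le\int_Z\kappa^{n-1}x\cdot\nu\le\int_\Sigma\kappa^{n-1}x\cdot\nu+CN\le n+C(\Lambda^2+N).
$$
Since $1\le|L|\le C$, it follows that
\begin{equation}\label{hullvol}
|L\setminus F|\le C(\Lambda^2+N).
\end{equation}

\item We compare $x\cdot\nu$ with $h_K(\nu)$. If $x\in\partial^*L$, the point $tx$ lies in $L\setminus K$ whenever $h_K(\nu_L)/h_L(\nu_L)<t\le1$. Integrating along rays, we get
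$$
n|L\setminus K|\ge\int h_L\Bigl(1-\frac{h_K^n}{h_L^n}\Bigr)_+dS_L\ge\int(h_L-h_K)_+\,dS_L\ge\int_Z\bigl(x\cdot\nu-h_K(\nu)\bigr)_+ .
$$
By \eqref{hullvol} and Proposition \ref{selection}(i), $|L\setminus K|\le C(\Lambda+N)$. Therefore
\begin{equation}\label{weights}
\int_\Sigma|h_K(\nu)-x\cdot\nu|=n\delta_F+2\int_\Sigma\bigl(x\cdot\nu-h_K(\nu)\bigr)_+\le C(\Lambda+N).
\end{equation}

\item We take $f=h_K$ in Lemma \ref{ABP}. Since $\kappa^{n-1}h_K(\nu)\ge c$,
$$
n+cN\le\int_\Sigma\kappa^{n-1}h_K(\nu)\le n+(n-1)\int_\Sigma(\kappa-1)h_K(\nu)+C\Lambda^2 .
$$
By \eqref{dilation} and \eqref{weights}, the last integral is at most $n\delta_F+C\Lambda(\Lambda+N)$. Hence $cN\le C\Lambda^2+C\Lambda N$. As $\Lambda$ is small, $N\le C\Lambda^2$.
\end{enumerate}

Now \eqref{hullvol} gives $|L\setminus F|\le C\Lambda^2$. Finally, by \eqref{boundsL},
$$
\frac r2\,\Ha(\partial L\setminus Z)\le\int_{\partial L\setminus Z}x\cdot\nu_L\,d\Ha=n|L|-\int_Zx\cdot\nu\le n|L\setminus F|+CN\le C\Lambda^2 .
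$$
\end{proof}

\section{The convex hull is close to a convex body with small deficit}\label{minkowski}
The measure $S_F$ has barycentre $0$. It is not concentrated on a great subsphere, because $\int_\Sigma(x\cdot e)(\nu\cdot e)\,d\Ha=1$ for each unit vector $e$. By (F1) there is a convex body $Y$ with $S_Y=S_F$. This is the classical convexification of $F$, see \cite{BBMP}.

Wulff's inequality, applied twice, gives
$$
n|Y|=P_Y(Y)=P_Y(F)\ge n|Y|^{\frac1n},\qquad n|Y|^{\frac{n-1}n}\le P_K(Y)=n(1+\delta_F).
$$
Consequently
\begin{equation}\label{Y}
1\le|Y|\le1+C\Lambda^2,\qquad\delta(Y,K)\le\delta_F\le\delta+\tau .
\end{equation}
Since $Y$ is convex, with volume at least $1$ and surface area at most $C$, its diameter is at most $C$.

\begin{proposition}\label{propQ}
There is a convex body $Q$ of volume $1$ and diameter at most $C$ such that $\delta(Q,K)\le\delta+\tau$ and $|E\Delta Q|\le C\delta^\beta$.
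\end{proposition}

\begin{proof}
We follow the usual approach to stability in Minkowski's problem, see \cite[Section 8.5]{Sch} and \cite{BMR}. Let $Y_1$ and $L_1$ be the dilates of $Y$ and $L$ with volume $1$. The set $Z$ gives the same contribution to $S_F$ and to $S_L$. Hence, by Proposition \ref{propcontact} and \eqref{Y}, the total variation of $S_{Y_1}-S_{L_1}$ is at most $C\Lambda^2$. Set
\begin{equation}\label{d}
d=\delta(Y_1,L_1)+\delta(L_1,Y_1)=\frac1n\int_{\Sp}(h_{L_1}-h_{Y_1})\,d(S_{Y_1}-S_{L_1}).
\end{equation}
This quantity does not change when $Y_1$ is translated, and both bodies have bounded diameter. In particular $d\le C\Lambda^2$.

By (F3), each of the two bodies contains a translate of the other one dilated by a factor $\rho=1-Cd^{1/n}$. Their widths $w_{Y_1}$, $w_{L_1}$ therefore differ by at most $Cd^{1/n}$ in every direction. If we translate $Y_1$ so that it contains $\rho L_1$, then
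$$
0\le h_{Y_1}-\rho h_{L_1}\le w_{Y_1}-\rho w_{L_1}\le Cd^{1/n}\quad\text{on }\Sp .
$$
Thus $|h_{Y_1}-h_{L_1}|\le Cd^{1/n}$. Coming back to \eqref{d}, we obtain $d\le Cd^{1/n}\Lambda^2$, that is,
$$
d\le C\Lambda^{\frac{2n}{n-1}}=C\delta^{2\beta}.
$$
By \eqref{FMP}, after another translation of $Y_1$, we have $|Y_1\Delta L_1|\le C\delta^\beta$. Since $|L_1\Delta F|\le2|L\setminus F|\le C\Lambda^2$, we deduce from \eqref{exponents} and Proposition \ref{selection}(i) that $|E\Delta\lambda Y_1|\le C\delta^\beta$.

Let $Q$ be the dilate of $\lambda Y_1$, about one of its points, with volume $1$. Then $|Q\Delta\lambda Y_1|=|\lambda^n-1|\le C\delta^\beta$ and $\delta(Q,K)=\delta(Y,K)$.
\end{proof}

\section{Conclusion}\label{conclusion}
\begin{proof}[Proof of Theorem \ref{thmconv}]
Assume \eqref{normal}, with $K$ an arbitrary convex body. If $\delta(E,K)=0$ or $\delta(E,K)\ge\delta_0$, a translate of $K$ has the required properties.

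Otherwise, approximate $K$ in the Hausdorff metric by smooth bodies $K_j$ with positive curvatures and volume $1$. They satisfy \eqref{normal} if $r$ and $R$ were chosen with some margin, and $\delta(E,K_j)\to\delta(E,K)$. Apply Proposition \ref{propQ} to $K_j$, with $\tau=\tau_j\to0$. The resulting bodies $Q_j$ have bounded diameters, and they meet a fixed ball because $|E\cap Q_j|\ge\frac12$. By Blaschke's selection theorem a subsequence converges, and its limit is the desired body $Q$.
\end{proof}

We now turn to convex sets.

\begin{proposition}\label{propconvex}
Let $K,Q$ be convex bodies with $\delta=\delta(Q,K)\le1$. Then
$$
\alpha(Q,K)\le n\sqrt{2\delta}+C\delta .
$$
\end{proposition}

\begin{proof}
Let $|K|=|Q|=1$ and $\e=\alpha(Q,K)/2<1$. After a translation,
$$
1-\e=|K\cap Q|=\max_x|K\cap(x+Q)| .
$$
For $0\le s\le1$ let $Q_s=(1-s)Q+sK$ and $\varphi(s)=|Q_s|^{1/n}$. The function $\varphi$ is concave, with $\varphi(0)=\varphi(1)=1$ and $\varphi'(0)=\delta$. Hence $\varphi\ge1$ and $|Q_s|\le1+Cs\delta$.

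We first estimate $M_s=\max_x|Q_s\cap(x+Q)|$. The set $K\cap Q_s$ contains $(1-s)(K\cap Q)+sK$, so the Brunn--Minkowski inequality gives
$$
|K\cap Q_s|\ge(1-\e)^{1-s}\ge(1-\e)(1+s\e).
$$
For every $x$,
$$
1-\e\ge|K\cap(x+Q)|\ge|K\cap Q_s|+|(x+Q)\cap Q_s|-|Q_s| .
$$
Together with $M_s\le1$, these inequalities give
$$
M_s\le1-s\e',\qquad\text{where }\ \e'=(\e-\e^2-C\delta)_+ .
$$

Let $\mu=M_s^{1/n}\le1-s\e'/n$. Since $Q+Q_s=2Q_{s/2}$, (F4) reads $2\varphi(s/2)\ge\mu+\varphi(s)/\mu$. Therefore
$$
2\varphi(s/2)-1-\varphi(s)\ge\frac{(1-\mu)(\varphi(s)-\mu)}{\mu}\ge(1-\mu)^2\ge\frac{s^2\e'^2}{n^2}.
$$
In terms of $q(s)=(\varphi(s)-1)/s$, this is $q(s/2)-q(s)\ge s\e'^2/n^2$. We add these inequalities for $s=1,\frac12,\frac14,\dots$ Since $q(1)=0$ and $q(0^+)=\delta$, we get $\delta\ge2\e'^2/n^2$. Thus
$$
2\e\le n\sqrt{2\delta}+2\e^2+C\delta ,
$$
and $\e^2\le C\delta$ by \eqref{FMP}.
\end{proof}

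\begin{proof}[Proof of Theorem \ref{mainthm}]
Since $\alpha\le2$, inequality \eqref{main} is trivial if $\delta(E,K)>1$. Otherwise let $Q$ be given by Theorem \ref{thmconv}. Then $\delta(Q,K)\le\delta(E,K)$ and $\alpha(E,K)\le\alpha(Q,K)+C\delta(E,K)^\beta$. Proposition \ref{propconvex} gives \eqref{main}, and so $m_n\ge1/(2n^2)$.

For the upper bounds, let $K=[0,1]^n$, $p=\lfloor n/2\rfloor$, $q=n-p$, and
$$
E_t=[0,e^{qt}]^p\times[0,e^{-pt}]^q,\qquad t>0 .
$$
Then $|E_t|=1$ and, as $t\to0$,
$$
\alpha(E_t,K)=2(1-e^{-pqt})\sim2pq\,t,\qquad
\delta(E_t,K)=\frac{pe^{-qt}+qe^{pt}}n-1\sim\frac{pq}2\,t^2 .
$$
Hence $m_n\le1/(8pq)$, where $8pq$ equals $2n^2$ for even $n$ and $2(n^2-1)$ for odd $n$. The inequality $\alpha^2\le8\delta$ in the plane is Proposition \ref{plane} of the Appendix.
\end{proof}

\section{An application and final remarks}\label{final}
Carlen and Maggi \cite{CM} and Barchiesi and Julin \cite{BJ} obtained stability estimates for the Brunn--Minkowski inequality with one convex summand by integrating \eqref{FMP} over parallel sets. The same method, applied to Theorem \ref{mainthm}, gives the sharp leading constant, uniformly in the ratio of the volumes.

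\begin{corollary}
Let $A\subset\R^n$ be compact and let $K$ be a convex body, with $|A|=|K|=1$. For $t>0$ set
$$
\Delta=\frac{1+t}{t}\left(|A+tK|^{\frac1n}-1-t\right).
$$
Then $\alpha(A,K)\le n\sqrt{2\Delta}+C\Delta^\beta$. For even $n$ and every $t>0$, the coefficient $n\sqrt2$ is optimal.
\end{corollary}

\begin{proof}
We may assume that $0$ is interior to $K$ and that $\Delta\le1$. Let $A_s=A+sK$, $f(s)=|A_s|^{1/n}$, $g(s)=f(s)-1-s\ge0$ and $\theta=t/(1+t)$. By the coarea formula, $s\mapsto|A_s|$ is locally absolutely continuous on $(0,\infty)$ with derivative $P_K(A_s)$. Thus $g'(s)=\delta(A_s,K)$ almost everywhere, and $g\le g(t)=\theta\Delta$ on $(0,t)$.

Let $\e=\alpha(A,K)/2$. For any $x$, the set $A\cup(x+K)$ has measure at least $1+\e$, and its sum with $sK$ is $A_s\cup(x+(1+s)K)$. By the Brunn--Minkowski inequality,
$$
|A_s\setminus(x+(1+s)K)|\ge\bigl((1+\e)^{1/n}+s\bigr)^n-(1+s)^n\ge(1+s)^{n-1}\log(1+\e).
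$$
Replacing $(1+s)K$ by $f(s)K$ decreases the left-hand side by at most $nf^{n-1}g$. Dividing by $f^n$, we deduce
$$
(1+s)\,\alpha(A_s,K)\ge2\log(1+\e)-4n\Delta\qquad(0<s<t).
$$
We integrate this inequality against $(1+s)^{-2}ds$, whose total mass on $(0,t)$ is $\theta$. By \eqref{main} and H\"older's inequality, since $1/(1-\beta)\ge2$,
$$
\theta\bigl(2\log(1+\e)-4n\Delta\bigr)\le\int_0^t\frac{n\sqrt{2g'}+C(g')^\beta}{1+s}\,ds\le\theta\bigl(n\sqrt{2\Delta}+C\Delta^\beta\bigr).
$$
The estimate follows by exponentiation.

For the optimality, take the unit cube and the box $A$ with $n/2$ sides $e^u$ and $n/2$ sides $e^{-u}$. Then $\Delta\sim u^2/2$ and $\alpha\sim nu$ as $u\to0^+$.
\end{proof}

\begin{remark}
Two questions are not settled here. For $n\ge3$ we do not know whether the remainder in \eqref{main} can be removed. Our proof gives $\alpha^2\le(2n^2+\eta)\delta$ only when $\delta$ is below a threshold depending on $n$ and $\eta>0$. For odd $n$, the value of $m_n$ is determined only up to the factor $n^2/(n^2-1)$.
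\end{remark}

\section{Appendix}
In this section $n=2$ and $K$ is any convex body with $|K|=1$. We write $P=P_K$. For a compact convex set $\Gamma$, possibly a segment, $P(\Gamma)$ is twice the mixed area of $\Gamma$ and $K$, so that $|\Gamma+tK|=|\Gamma|+tP(\Gamma)+t^2$.

Let $r(\Gamma)$ and $R(\Gamma)$ be the inradius and the circumradius of $\Gamma$ relative to $K$. The Bonnesen--Blaschke inequality (see \cite[Lemma 4.1]{BLYZ}) states that
\begin{equation}\label{bonnesen}
P(\Gamma)\ge t+\frac{|\Gamma|}t\qquad\text{if } r(\Gamma)\le t\le R(\Gamma),\ t>0 .
\end{equation}

We need a variant of Dar's inequality in the plane. Related arguments based on \eqref{bonnesen} can be found in \cite{XL,Xi}.

\begin{lemma}\label{darplane}
Let $L$ be a convex body with $|L|\ge1$ and $r(L)<1$, and let $\mu=\max_x|L\cap(x+K)|$. Then $P(L)\ge\mu+|L|/\mu$.
\end{lemma}

\begin{proof}
For $0\le t\le r(L)$ let $L_t=\{x:x+tK\subset L\}$. These sets depend continuously on $t$, and $\frac d{dt}|L_t|=-P(L_t)$, see \cite[Section 7.5]{Sch}. Since $L_t+tK\subset L$, we have $P(L_t)\le P(L)-2t$.

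As $R(L)\ge1$, there is a largest $T\in[0,r(L)]$ with $R(L_T)\ge1-T$. Either $R(L_T)=1-T$, or $T=r(L)$ and $|L_T|=0$. In both cases $L_T$ contains a compact convex set $\Gamma$ with $R(\Gamma)=1-T$ and $|\Gamma|=|L_T|$. The set $\Gamma+TK$ lies in $L$ and in a translate of $K$. By \eqref{bonnesen},
$$
\mu\ge|\Gamma|+TP(\Gamma)+T^2\ge T+\frac{|L_T|}{1-T}.
$$
Hence $T\le\mu$ and
$$
|L|=|L_T|+\int_0^TP(L_t)\,dt\le(\mu-T)(1-T)+TP(L)-T^2 .
$$
This gives $\mu P(L)-\mu^2-|L|\ge(\mu-T)(P(L)-1-\mu)$, which is nonnegative because $P(L)\ge2$ and $\mu\le1$.
\end{proof}

\begin{lemma}\label{subset}
Let $E$ be a set of area $1$ contained in a convex body $L$, and let $\e=\alpha(E,K)/2$. Then $P(L)\ge2+\e^2$.
\end{lemma}

\begin{proof}
Write $|L|=1+\eta$ and $\rho=r(L)$. Every translate of $K$ meets $E$ in area at most $1-\e$. We distinguish three cases.

\begin{enumerate}
\item Assume $\rho<1$. In Lemma \ref{darplane} we have $\mu\le t:=\min\{1,1-\e+\eta\}$. Moreover $|L|\ge t+\e$ and $t\ge1-\e$. Since $x\mapsto x+|L|/x$ is nonincreasing on $(0,1]$,
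$$
P(L)\ge t+1+\frac\e t\ge t+1+\e(2-t)\ge1+(1-\e)^2+2\e=2+\e^2 .
$$

\item Assume $\rho\ge1$ and $\e\le s:=1/\rho$. Since $L$ contains a translate of $K$, we have $\eta\ge\e$. By \eqref{bonnesen},
\begin{equation}\label{bs}
P(L)\ge\frac1s+s(1+\eta),
\end{equation}
and so $P(L)\ge2+s\e\ge2+\e^2$.

\item Assume $\rho\ge1$ and $\e>s$, so that $\rho>1$. Let $w$ be a longest chord of $K$, seen as a vector, and $v=(\rho-1)w$. Up to a translation, $L$ contains both $K$ and $K+v$. The integer $j=\lceil1/(\rho-1)\rceil$ is at most $1/(1-s)$, and $K$, $K+jv$ have disjoint interiors. Thus
$$
1=|K\setminus(K+jv)|\le j\,|K\setminus(K+v)| ,
$$
which gives $|K\cup(K+v)|\ge2-s$. Therefore $2(1-\e)\ge2-s-\eta$, that is, $\eta\ge2\e-s$. By \eqref{bs},
$$
P(L)\ge2+\e^2+\frac{(1-s)^2}s-(\e-s)^2\ge2+\e^2 .
$$
\end{enumerate}
\end{proof}

\begin{proposition}\label{plane}
Every planar set $E$ of finite perimeter and finite positive area satisfies $\alpha(E,K)^2\le8\,\delta(E,K)$.
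\end{proposition}

\begin{proof}
By approximation and Reshetnyak's continuity theorem, we may assume that $E$ is a smooth bounded open set with $|E|=1$. We have to prove that $P(E)\ge2+\e^2$, where $\e=\alpha(E,K)/2$.

Let $E_1,\dots,E_k$ be the connected components of $E$, the largest area being $a=|E_1|$. Then $P(E)=\sum_iP(E_i)$. If $a\le\frac49$, Wulff's inequality gives
$$
P(E)\ge2\sum_i\sqrt{|E_i|}\ge\frac2{\sqrt a}\ge3\ge2+\e^2 .
$$

Assume now $a>\frac49$, and let $L$ be the closed convex hull of $E_1$. The outer boundary of $E_1$ is a Jordan curve which visits the extreme points of $L$ in their cyclic order. Since $h_K$ is sublinear, $P(E_1)\ge P(L)$. Let $\e_1=\alpha(E_1,K)/2$. Lemma \ref{subset}, after scaling, and Wulff's inequality for $E\setminus E_1$ give
$$
P(E)\ge\sqrt a\,(2+\e_1^2)+2\sqrt{1-a}.
$$
Every translate of $\sqrt a\,K$ is contained in a translate of $K$, so $1-\e\ge a(1-\e_1)$. By convexity of the square,
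$$
\e^2\le1-a+a\e_1^2\le1-a+\sqrt a\,\e_1^2 .
$$
Therefore
$$
P(E)-\e^2\ge2\sqrt a+2\sqrt{1-a}-(1-a).
$$
The right-hand side is concave in $a$. It equals $2$ at $a=1$ and $(7+6\sqrt5)/9>2$ at $a=\frac49$, so it is at least $2$ on $[\frac49,1]$.
\end{proof}

\end{document}
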